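\documentclass[a4paper]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{ass}{General Assumptions}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{openprob}[thm]{Open problem}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Rn}{{\R^n}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CL}{C_{\LL}}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capp}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
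\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\cL}{\capp_{\LL}}

\begin{document}

\title{Wiener criteria and the Kellogg property\\
for nonlocal equations with arbitrary L\'evy kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract}.
We prove a Wiener criterion for every L\'evy operator on $\Rn$, with no
symmetry, scaling or ellipticity assumption.
For symmetric operators whose symbols satisfy a doubling condition, we express
it through capacities of level sets of the fundamental solution.
The usual criterion with balls can fail already for stable operators.

We also find the critical order for the Kellogg property, which is Hunt's
hypothesis (H). It holds whenever the symbol grows at least like $|\xi|^{2s}$
with $s>n/(n+1)$. For each $s<n/(n+1)$ it fails for the sum of $(-\Delta)^s$
and a suitable jump operator. It also fails for a subordinator without drift.
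These are counterexamples to Getoor's conjecture.}

\medskip
\noindent{\small\emph{Key words and phrases}: Boundary regularity, capacity,
Getoor's conjecture, Hunt's hypothesis, Kellogg property, L\'evy operator,
polar set, thinness, Wiener criterion.}

\medskip
\noindent{\small\emph{Mathematics Subject Classification} (2020):
Primary: 31C15. Secondary: 35R11, 60G51, 60J45.}

\section{Introduction}

This paper is about regular boundary points for the equation $\LL u=0$, where
\[
\LL u(x)=-\operatorname{div}(a\nabla u)(x)-b\cdot\nabla u(x)
+\int_{\Rn}\bigl(u(x)-u(x+y)+\chi_{\{|y|<1\}}\,y\cdot\nabla u(x)\bigr)\,d\nu(y)
\]
is a \emph{L\'evy operator}. Here $a$ is a positive semidefinite symmetric
matrix, $b\in\Rn$, and $\nu$ is any measure on $\Rn\setminus\{0\}$ with
$\int\min\{1,|y|^2\}\,d\nu<\infty$. The symbol of $\LL$ is
\begin{equation}\label{eq-psi}
\psi(\xi)=a\xi\cdot\xi-ib\cdot\xi
+\int_{\Rn}\bigl(1-e^{i\xi\cdot y}+i\chi_{\{|y|<1\}}\,\xi\cdot y\bigr)\,d\nu(y),
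\end{equation}
and $\LL$ is \emph{symmetric} if $\psi$ is real. We write
$V(\la)=|\{\xi:|\psi(\xi)|\le\la\}|$.

For a purely nonlocal operator with a symmetric kernel comparable to
$|y|^{-n-2s}$, $2s\le n$, a point $x_0\in\partial\Om$ is regular exactly when
\begin{equation}\label{eq-balls}
\int_0^1\frac{C_{s,2}(B(x_0,r)\setminus\Om)}{r^{n-2s}}\,\frac{dr}{r}=\infty,
\end{equation}
where $C_{s,2}$ is the Sobolev capacity of $W^{s,2}(\Rn)$.
This follows from Kim--Lee--Lee~\cite{KLL} and
Bj\"orn--Bj\"orn--Kim~\cite[Theorem~1.4]{BBK}.
Moreover, the irregular points form a set of zero capacity
\cite[Theorem~1.5]{BBK1}.
Those papers cover nonlinear equations too, but they depend on the symmetry of
the kernel and on its two-sided pointwise bounds.
We ask what becomes of these two basic theorems, for linear translation
invariant equations, when both assumptions are dropped.

Let $X$ be the L\'evy process generated by $-\LL$, with $X_0=0$, and let $p_t$
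be the law of $X_t$, i.e.\ the heat kernel. For a Borel set $E$, put
\[
\tau_E^x=\inf\{t>0:x+X_t\in E\},\qquad R^\la_E(x)=\EE e^{-\la\tau^x_E},\qquad
\CL^\la(E)=\la\int_{\Rn}R_E^\la\,dx.
\]
Thus $R^\la_E$ is the capacitary potential of $E$ for $\LL+\la$, and
$\CL^\la(E)$ is its capacity. The superscript is omitted when $\la=1$.
The set $E$ is \emph{thin} at $x$ if $\tau_E^x>0$ a.s.
We localize the capacity by using the heat kernel in place of the Lebesgue measure:
\[
\cL(E,x,t):=\int_{\Rn}R_E^{1/t}(x+y)\,dp_t(y).
\]
With $t=r^{2s}$, this takes over the role of the quotient in \eqref{eq-balls}.
We say that $\LL$ satisfies (AC) if the fundamental solution
$G=\int_0^\infty e^{-t}p_t\,dt$ of $\LL+1$ is absolutely continuous.
This includes parabolic operators such as $\partial_t+(-\Delta)^s$.

\begin{thm}\label{thm-Wiener}
\textup{(Wiener criterion)}
Let $\LL$ be any L\'evy operator. A Borel set $E$ is thin at $x_0$ if and only if
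\begin{equation}\label{eq-Wiener}
\int_0^1\cL(E,x_0,t)\,\frac{dt}{t}<\infty.
\end{equation}
Moreover, for all $t>0$,
\begin{equation}\label{eq-decay}
\PP(\tau_E^{x_0}>t)\le
2\exp\biggl(-\frac1{16}\int_0^t\cL(E,x_0,r)\,\frac{dr}{r}\biggr).
\end{equation}
If $\LL$ satisfies \textup{(AC)} and $\Om$ is a bounded open set, then
$x_0\in\partial\Om$ is regular if and only if the integral in
\eqref{eq-Wiener} diverges for $E=\Om^c$.
\end{thm}

For symmetric $\LL$, the capacity $\CL$ is the Sobolev capacity associated with
the form $(2\pi)^{-n}\int(1+\psi)|\hat u|^2\,d\xi$,
see Fukushima--Oshima--Takeda~\cite{FOT}.
A mild condition on the symbol then allows a criterion in terms of $\CL$.

\begin{thm}\label{thm-level}
Assume that $\LL$ is symmetric, that $G(0)=\infty$ and that
\begin{equation}\label{eq-doubling}
V(2\la)\le DV(\la)<\infty\quad\text{for all }\la\ge1.
\end{equation}
Then a Borel set $E$ is thin at $x_0$ if and only if
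\begin{equation}\label{eq-level}
\int_1^\infty\CL(\{x\in E:G(x-x_0)>\la\})\,d\la<\infty.
\end{equation}
\end{thm}

Theorem~\ref{thm-level} applies to every symmetric operator with
$\psi(\xi)\simeq|\xi|^{2s}$, $2s\le n$, and then $\CL\simeq C_{s,2}$.
Boundary regularity for this class was recently studied by
Grube--Ros-Oton~\cite{GR} under smoothness assumptions on the domain.
The next result shows that these operators need not have the same
regular points, although their capacities are comparable.

\begin{cor}\label{cor-stable}
Let $\LL$ be symmetric, with $\psi$ positive on $\Rn\setminus\{0\}$ and
homogeneous of degree $2s<n$, $0<s<1$. Then \eqref{eq-balls} implies that $x_0$
is regular. The converse holds for all bounded open $\Om$ and
$x_0\in\partial\Om$ if and only if $\Phi:=\int_0^\infty p_t\,dt$ is bounded on
the unit sphere. In particular, it fails for
$\LL=\sum_{i=1}^n(-\partial_i^2)^s$ when $n\ge1+4s$.
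\end{cor}

The operator $\LL$ has the \emph{Kellogg property} if
\[
\CL(\{x\in E:E\text{ is thin at }x\})=0\quad\text{for every Borel set }E.
\]
Under (AC) this is Hunt's hypothesis (H), that semipolar sets are polar.
It fails for $d/dx$ and for the heat operator.
Getoor conjectured some fifty years ago that essentially all L\'evy processes
satisfy (H), the exceptions being extremely nonsymmetric ones such as uniform
motion, see Hu--Sun~\cite{HS}.
We show that the answer depends on a critical order.

\begin{thm}\label{thm-Kellogg}
\begin{enumerate}
\item\label{K-a}
If $V(\la)=O(\la^d)$ as $\la\to\infty$, for some $d<\frac12(n+1)$, then $\LL$
satisfies \textup{(AC)} and has the Kellogg property.
In particular, this is so if $|\psi(\xi)|\ge c|\xi|^{2s}$ for large $|\xi|$,
with $c>0$ and
\[
s>\frac{n}{n+1}.
\]
\item\label{K-b}
If $0<s<n/(n+1)$, then there is a L\'evy operator $\MM$ without second order
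part such that, for $\LL=(-\Delta)^s+\MM$, some compact set of positive capacity
is thin at every point. When $n\ge2$, the same $\MM$ works for
$(-\Delta)^s+\MM+b\cdot\nabla$ for every $b\in\Rn$.
\end{enumerate}
\end{thm}

Thus the Kellogg property of $(-\Delta)^s$ survives the addition of every L\'evy
operator when $s>n/(n+1)$, but not when $s<n/(n+1)$.
The exponent $\frac12(n+1)$ in \ref{K-a} is that of the heat operator on
$\R^{n-1}\times\R$. For $s>\frac12$, every one-dimensional projection of the
process in \ref{K-b} has unbounded variation and satisfies (H), by \ref{K-a}.
So the failure is not caused by a uniform motion in any direction.

A subordinator satisfying (H) has zero drift~\cite{HS}.
Whether the converse holds is a concrete case of Getoor's problem,
see Hu--Sun--Zhang~\cite{HSZ}. It does not.

\begin{thm}\label{thm-sub}
Let $\nu_0$ be a measure on $\R\setminus\{0\}$ with
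$\int\min\{1,|y|\}\,d\nu_0<\infty$. Then there is a measure
$\nu_1=\sum_j(c_j^+\delta_{y_j}+c_j^-\delta_{-y_j})$, with $y_j\downarrow0$ and
$\int|y|\,d\nu_1<\infty$, such that for
\[
\LL u(x)=\int_{\R}(u(x)-u(x+y))\,d(\nu_0+\nu_1)(y)
\]
some compact set of positive capacity is thin at every point.
One can require either that $c_j^-=0$ for all $j$, or that $c_j^+/c_j^-\to1$.
\end{thm}

A one-sided stable $\nu_0$ gives a driftless subordinator with smooth transition
densities that violates (H). A symmetric stable $\nu_0$ gives an example whose
L\'evy measure is asymptotically symmetric at the origin.

We now describe the earlier work.
The criterion goes back to Wiener~\cite{Wie}. For Riesz potentials see
Landkof~\cite{Lan}, and for Markov chains with well-behaved Green functions see
Lamperti~\cite{Lam}.
The classical proofs use that the fundamental solution is roughly constant on
annuli. Even for stable operators this can fail, as can the Harnack inequality,
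see Bogdan--Sztonyk~\cite{BS}.
For general L\'evy processes, the criteria that we know of concern special sets,
notably half-lines (Rogozin) and points (Kesten and Bretagnolle), see
Bertoin~\cite{Ber}.
Theorems~\ref{thm-Wiener} and~\ref{thm-level} resemble in form the criteria for
the heat equation due to Landis~\cite{Landis} and Evans--Gariepy~\cite{EG},
respectively. Recent criteria for parabolic operators with Gaussian type
fundamental solutions are given by Jung--Kim--Lee~\cite{JKL} and
Garofalo~\cite{Gar}.

Kanda~\cite{Kan76} and Forst~\cite{For} proved (H) under (AC) and the sector
condition $|{\im\psi}|\le C(1+\re\psi)$. Rao~\cite{Rao} replaced $C$ by a slowly
growing function of $\re\psi$, and this was extended in \cite{HSZ}.
Hansen--Netuka~\cite{HN} instead assume a triangle property of the Green function.
The sector condition covers the case $\re\psi\ge c|\xi|^2$ of
Theorem~\ref{thm-Kellogg}\ref{K-a}. The case $n=1$ is also classical, since $G$ is
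then continuous. Theorem~\ref{thm-Kellogg}\ref{K-a} assumes no relation between
$\im\psi$ and $\re\psi$.

Section~\ref{sect-prelim} collects the classical facts that we need.
Theorem~\ref{thm-Wiener} is proved in Section~\ref{sect-Wiener}, and
Theorem~\ref{thm-level} and its corollary in Section~\ref{sect-level}.
Section~\ref{sect-Kellogg} contains the proof of
Theorem~\ref{thm-Kellogg}\ref{K-a}. The counterexamples are constructed in
Section~\ref{sect-examples}. The borderline case $s=n/(n+1)$ is left open.

\section{Capacities, thin sets and regular points}\label{sect-prelim}

\begin{ass}
From now on, $\LL\ne0$ is a L\'evy operator on $\Rn$, $n\ge1$, the set $E$ is
Borel, and $\Om$ is bounded and open.
\end{ass}

(Theorem~\ref{thm-Wiener} is trivial for $\LL=0$.)
The process $X$ is right-continuous with left limits,
$\EE e^{i\xi\cdot X_t}=e^{-t\psi(\xi)}$, and $(\FF_t)$ is its usual filtration.
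The resolvent is $U^\la f(x)=\EE\int_0^\infty e^{-\la t}f(x+X_t)\,dt$.
Absolutely continuous measures are identified with their densities,
$\varphi_\delta$ is a standard mollifier, and $\lesssim$, $\gtrsim$ and $\simeq$
denote inequalities up to constants.

The following facts can be found in Blumenthal--Getoor~\cite[Chapter~I]{BG},
Hawkes~\cite{Haw}, Bertoin~\cite[Chapters~I and~II]{Ber} and
Sato~\cite[Sections~40--42]{Sato}.

\begin{prop}\label{prop-facts}
\begin{enumerate}
\item\label{f-01}
$\tau_E^x$ is a stopping time and $\PP(\tau^x_E=0)\in\{0,1\}$.
Hence $E$ is thin at $x$ if and only if $R_E(x)<1$.
\item\label{f-approx}
$R_E(x)=\sup_K R_K(x)$ over compact $K\subset E$.
If $x\notin E$, then $R_E(x)=\inf_O R_O(x)$ over open $O\supset E$.
\item\label{f-Choquet}
$\CL^\la(E)=\sup_K\CL^\la(K)$ over compact $K\subset E$. On compact sets,
$\CL^\la$ is finite and continuous along decreasing sequences.
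\item\label{f-equil}
Each compact set $K$ carries a measure $\mu_K$ of mass $\CL(K)$ such that
$U^1(\mu_K*\varphi_\delta)=R_K*\varphi_\delta\le1$.
If $\LL$ is symmetric and every $p_t$ is bounded and continuous, then
$R_K=G*\mu_K$ everywhere.
\item\label{f-AC}
Under \textup{(AC)}, $R_E$ is lower semicontinuous, and $\CL(E)=0$ if and only
if $E$ is polar, i.e.\ $R_E\equiv0$.
\end{enumerate}
\end{prop}

Since $\LL\ne0$, the process a.s.\ leaves every bounded set.

\begin{deff}
For bounded $g\in C(\Rn)$, the generalized solution of the Dirichlet problem in
$\Om$ is $Hg(x)=\EE g(x+X_\tau)$, where $\tau=\tau^x_{\Om^c}$.
A point $x_0\in\partial\Om$ is \emph{regular} if $Hg(x)\to g(x_0)$ as
$\Om\ni x\to x_0$, for all such $g$.
\end{deff}

The next lemma is standard, but its proof is short.

\begin{lem}\label{lem-reg}
Under \textup{(AC)}, $x_0\in\partial\Om$ is regular if and only if $\Om^c$ is not
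thin at $x_0$.
\end{lem}

\begin{proof}
If $R_{\Om^c}(x_0)=1$, then lower semicontinuity shows that $\tau^x_{\Om^c}\to0$
in probability as $x\to x_0$. By the right-continuity of $X$, $x_0$ is regular.

Suppose that $x_0$ is regular and that $\tau:=\tau_{\Om^c}^{x_0}>0$ a.s.
For $g(x)=\min\{|x-x_0|,1\}$, the Markov property gives
\[
\EE g(x_0+X_\tau)=\lim_{t\to0}\EE[Hg(x_0+X_t)\chi_{\{t<\tau\}}]=0.
\]
So $X_\tau=0$ a.s. Restarting the process at $\tau$ repeatedly, we find that
$x_0+X$ never leaves $\Om\cup\{x_0\}$, which is impossible.
\end{proof}

\section{Proof of Theorem~\ref{thm-Wiener}}\label{sect-Wiener}

Our substitute for the Harnack inequality is a special case of the maximal
correlation inequality of Dembo--Kagan--Shepp~\cite{DKS}.

\begin{lem}\label{lem-corr}
Let $r>0$ and let $Z$ be a bounded random variable determined by
$(X_u)_{u\ge2r}$. Then
\[
\EE\bigl[\EE[Z\mid\FF_r]^2\bigr]\le\tfrac12(\EE Z)^2+\tfrac12\EE Z^2.
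\]
\end{lem}

\begin{proof}
The claim says that $\Var\EE[Z\mid\FF_r]\le\frac12\Var Z$, so we may assume that
$\EE Z=0$. The increments $Y_1=X_r$ and $Y_2=X_{2r}-X_r$ are independent and have
the same law. By the Markov property, $\EE[Z\mid\FF_{2r}]=f(Y_1+Y_2)$ for some
bounded Borel function $f$, and $\EE[Z\mid\FF_r]=g(Y_1)$ with
$g(y)=\EE f(y+Y_2)$. As $g(Y_1)$ and $g(Y_2)$ are orthogonal, we get
\[
2\EE g(Y_1)^2=\EE\bigl[f(Y_1+Y_2)(g(Y_1)+g(Y_2))\bigr]
\le(\EE Z^2)^{1/2}\bigl(2\EE g(Y_1)^2\bigr)^{1/2}.\qedhere
\]
\end{proof}

Let $x_0=0$, fix $t>0$ and put, for $j=0,1,\dots$\,,
\begin{equation}\label{eq-Bj}
a_j=2^{-j}t,\qquad I_j=(a_{j+1},a_j],\qquad
B_j=\{X_u\in E\text{ for some }u\in I_j\}.
\end{equation}
Let $N=\sum_{j\ge0}\chi_{B_j}$. We iterate Lemma~\ref{lem-corr} as in the hitting
estimate for random walks on expanders by Ajtai--Koml\'os--Szemer\'edi~\cite{AKS}.

\begin{lem}\label{lem-avoid}
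We have $\PP(N=0)\le\exp(-\frac18\EE N)$.
\end{lem}

\begin{proof}
Let $h_{-2}=h_{-1}=1$ and
\[
h_j=\PP(B_j^c\cap B_{j-2}^c\cap B_{j-4}^c\cap\dots\mid\FF_{a_{j+2}}),\quad j\ge0,
\]
where the intersection stops at the index $0$ or $1$. By the Markov property,
$h_{j-2}$ is a function of $X_{a_j}$. Hence $Z=\chi_{B_j^c}h_{j-2}$ is determined
by $(X_u)_{u\ge2a_{j+2}}$, and $h_j=\EE[Z\mid\FF_{a_{j+2}}]$.
Since $(\EE Z)^2\le\PP(B_j^c)\EE Z^2$, Lemma~\ref{lem-corr} yields
\[
\EE h_j^2\le\bigl(1-\tfrac12\PP(B_j)\bigr)\EE h_{j-2}^2.
\]
As $\PP(N=0)^2\le\EE h_j^2$ for all $j$, we obtain
$\PP(N=0)^2\le\exp(-\frac12\sum\PP(B_j))$, both for the sum over even $j$ and for
the sum over odd $j$. Multiply the two estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-Wiener}]
Let $x_0=0$. By the Markov property,
\[
\cL(E,0,r)=\EE F(r),\quad\text{where }
F(r)=\sup\{e^{1-u/r}:u>r\text{ and }X_u\in E\}
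\]
and $\sup\varnothing=0$. If $B_j$ occurs, then $F\ge e^{-3}$ on $I_{j+1}$.
On the other hand, $e^{1-u/r}\le r/u$, so that
\[
F(r)\le\frac rt+\sum_{j=0}^\infty\frac{2r}{a_j}\chi_{\{r<a_j\}}\chi_{B_j}.
\]
Integration gives
\begin{equation}\label{eq-sum-int}
\frac{\log2}{e^3}\,\EE N\le\int_0^t\cL(E,0,r)\,\frac{dr}{r}\le1+2\EE N.
\end{equation}
Since $N=0$ when $\tau^0_E>t$, Lemma~\ref{lem-avoid} implies \eqref{eq-decay}.
If the integral in \eqref{eq-Wiener} diverges, then \eqref{eq-decay} shows that
$\tau_E^0=0$ a.s. If it converges, then $N<\infty$ a.s.\ by \eqref{eq-sum-int},
and so $\tau^0_E>0$ a.s. The last assertion follows from Lemma~\ref{lem-reg}.
\end{proof}

\section{Proofs of Theorem~\ref{thm-level} and Corollary~\ref{cor-stable}}
\label{sect-level}

\emph{In this section, $\LL$ is symmetric and satisfies \eqref{eq-doubling}.}

\medskip

Splitting $\Rn$ according to the dyadic size of $T\psi$, we see from
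\eqref{eq-doubling} that
\begin{equation}\label{eq-diag}
\int_{\Rn}(1+T\psi)e^{-T\psi}\,d\xi\simeq\int_{\Rn}e^{-T\psi}\,d\xi\simeq V(1/T),
\quad 0<T\le1.
\end{equation}
Hence $p_t(x)$ is continuous in $(t,x)$ for $t>0$, vanishes as $|x|\to\infty$, and
satisfies $p_t\le p_t(0)$. Also, $p_{\theta T}(0)\le C_\theta p_T(0)$ for
$0<\theta,T\le1$. The function $G$ is lower semicontinuous, while
\[
W(t,x):=\int_t^\infty e^{-r}p_r(x)\,dr=e^{-t}(p_t*G)(x),\quad t>0,
\]
is continuous. Although $G$ may be infinite away from the origin, $W$ always
satisfies a Harnack inequality.

\begin{lem}\label{lem-Harnack}
There are $\eps>0$ and $C\ge1$ such that for each $0<t\le\eps$ there is a compact
set $Q=-Q$ with $\PP(X_r\in Q)\ge\frac12$ for $0\le r\le t$ and
\[
W(t,z+y)\le CW(2t,z)\quad\text{for all }z\in\Rn\text{ and }y\in Q.
\]
\end{lem}

\begin{proof}
Let $T=t/\eps\le1$, where $\eps<1$ will be chosen at the end. Let $m$ be the
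probability measure proportional to $e^{-T\psi}\,d\xi$. By \eqref{eq-diag},
$\int\psi\,dm\le C_0/T$ for some $C_0\ge1$. Put
\[
\rho(y)=\biggl(\int(1-\cos\xi\cdot y)\,dm(\xi)\biggr)^{1/2}
=\biggl(1-\frac{p_T(y)}{p_T(0)}\biggr)^{1/2}
\quad\text{and}\quad Q=\{\rho\le\tfrac14\}.
\]
Since $\sqrt2\rho(y)=\|1-e^{i\xi\cdot y}\|_{L^2(m)}$, the function $\rho$ is
subadditive. Let $Q_k=Q+\dots+Q$, with $k$ terms. These sets exhaust $\Rn$,
as $Q$ is a neighbourhood of $0$. Moreover,
\[
\nu(Q^c)\le16\int\rho^2\,d\nu\le16\int\psi\,dm\le16C_0/T.
\]
Let $Y$ be the process $X$ with its jumps outside $Q$ removed. Its symbol lies
between $\psi-2\nu(Q^c)$ and $\psi$. So $Y_r$ has a continuous density $q_r$, and
$q_{t/2}\le C_\eps p_T(0)$. We also have
\begin{equation}\label{eq-moment}
\EE\rho(Y_r)^2\le\EE\rho(X_r)^2=\int(1-e^{-r\psi})\,dm\le C_0r/T.
\end{equation}

1. \emph{A lower bound for $p_{kT}$.}
With $r=T/(32C_0)$, \eqref{eq-moment} gives
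$\frac12\le\PP(X_r\in Q)\le|Q|p_r(0)$. Hence $|Q|p_T(0)\ge4\kappa$ for some
$0<\kappa\le\frac14$ independent of $T$ and $\eps$. We claim that
\begin{equation}\label{eq-chain}
p_{kT}\ge\kappa^kp_T(0)\quad\text{on }Q_{k+2},\quad k=1,2,\dots.
\end{equation}
On $Q_3$ we have $\rho\le\frac34$ and thus $p_T\ge\frac14p_T(0)$, which gives the
case $k=1$. If \eqref{eq-chain} holds for $k$, and $z=z'+z''$ with
$z'\in Q_{k+1}$ and $z''\in Q_2$, then
\[
p_{(k+1)T}(z)\ge\int_Qp_{kT}(z'+v)p_T(z''-v)\,dv\ge\kappa^{k+1}p_T(0).
\]

2. \emph{An upper bound for $q_t$.}
Assume that $\eta:=128C_0\eps\le1$. For $r\le t$, each of the events
$\{\rho(X_r)\ge\frac18\}$ and $\{\rho(Y_r)\ge\frac18\}$ has probability at most
$\eta/2\le\frac12$. In particular, $\PP(X_r\in Q)\ge\frac12$ and
$\PP(Y_r\in Q)\ge\frac12$. If $\sigma$ is the exit time of $Y$ from $Q$, then
$\rho(Y_\sigma)\ge\frac14$, and the strong Markov property gives
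\[
\tfrac12\PP(\sigma\le t)\le\PP(\rho(Y_t)\ge\tfrac18)\le\tfrac12\eta.
\]
As the jumps of $Y$ lie in $Q$, we have $Y_\sigma\in Q_2$. Iterating, we get
$\PP(Y_{t/2}\notin Q_{2i})\le\eta^i$ for $i\ge1$. Since $q_t=q_{t/2}*q_{t/2}$, it
follows that $q_t\le2C_\eps\eta^ip_T(0)$ outside $Q_{4i}$, while
$q_t\le C_\eps p_T(0)$ everywhere.

3. \emph{Conclusion.}
Let $y\in Q$ and let $i\ge0$ be minimal with $z+y\in Q_{4i+4}$. Then
$q_t(z+y)\le2C_\eps\eta^ip_T(0)$. Since $z-Q\subset Q_{4i+6}$, \eqref{eq-chain}
shows that $(q_t*p_{(4i+4)T})(z)\ge\frac12\kappa^{4i+4}p_T(0)$. Therefore, for all
$z\in\Rn$,
\[
q_t(z+y)\le C\sum_{i=0}^\infty(\eta\kappa^{-4})^i(q_t*p_{(4i+4)T})(z).
\]
Convolve this with the law of $X_t-Y_t$, which turns $q_t$ into $p_t$, and then
with $e^{-t}G$. As $t\le T\le1$, we obtain
\[
W(t,z+y)\le Ce^4\sum_{i=0}^\infty(\eta e^4\kappa^{-4})^iW(t+(4i+4)T,z)
\le2Ce^4W(2t,z),
\]
provided that $\eps$ is so small that $\eta e^4\kappa^{-4}\le\frac12$.
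\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-level}]
Let $x_0=0$ and $E_k=E\cap\{G>2^k\}$. For compact $K$ we have
$\int G\,d\mu_K=R_K(0)\le1$. By Proposition~\ref{prop-facts}, this implies that
$\CL(\{G>\la\})\le1/\la$, that $\{G=\infty\}$ is polar, and that
\begin{equation}\label{eq-shell}
R_{E_k\setminus E_{k+1}}(0)\le2^{k+1}\CL(E_k).
\end{equation}
Condition \eqref{eq-level} is equivalent to $\sum_{k\ge0}2^k\CL(E_k)<\infty$.
If it holds, then \eqref{eq-shell} and subadditivity give $R_{E_k}(0)<1$ for large
$k$. Since $\{G>2^k\}$ is a neighbourhood of $0$, the set $E$ is thin at $0$.

Conversely, let $E$ be thin at $0$. As $\{0\}$ is polar,
Proposition~\ref{prop-facts}\ref{f-approx} lets us assume that $E$ is open. Then
$E_k$ is open, and so is the space-time set
\[
\Gamma_k=\{(r,y)\in(0,\infty)\times E:2^{k-1}<W(r,y)<2^k\}.
\]
Let $H_k$ be the event that $(r,X_r)\in\Gamma_k$ for some $r>0$. Take a compact
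$K\subset E_k$, and let $f=\mu_K*\varphi_\delta$ with $\delta$ so small that $f=0$
outside $E_k$. For $y\in E_k$, the function $W(\,\cdot\,,y)$ decreases from
$G(y)>2^k$ to $0$, and hence
$\int_0^\infty\chi_{\Gamma_k}(r,y)e^{-r}p_r(y)\,dr=2^{k-1}$. The strong Markov
property at the hitting time of $\Gamma_k$ now yields
\[
2^{k-1}\CL(K)=\EE\int_0^\infty e^{-r}\chi_{\Gamma_k}(r,X_r)f(X_r)\,dr
\le\PP(H_k)\sup U^1f\le\PP(H_k).
\]
So $2^{k-1}\CL(E_k)\le\PP(H_k)$, and it suffices to show that
$\sum_k\PP(H_k)<\infty$.

We use the notation \eqref{eq-Bj} with $t=\eps$ from Lemma~\ref{lem-Harnack}. Let
\[
\sigma_{j,k}=\inf\{r>a_{j+1}:(r,X_r)\in\Gamma_k\}.
\]
Since $W(\eps,\cdot\,)$ is bounded, there is $k_0$ such that
$\Gamma_k\subset(0,\eps)\times\Rn$ for $k\ge k_0$. As $\Gamma_k$ is open and $X$ is
right-continuous, $H_k\subset\bigcup_j\{\sigma_{j,k}<a_j\}$ for such $k$.

Suppose that $\sigma:=\sigma_{j,k}<a_j$. Then $B_j$ occurs and
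$2^{k-1}\le W(\sigma,X_\sigma)\le2^k$. Let $Q$ be the set that
Lemma~\ref{lem-Harnack} provides for the time $a_{j+1}$. Given $\FF_\sigma$, we have
$X_{a_j}-X_\sigma\in Q$ with probability at least $\frac12$. In that case,
\[
W(\sigma,X_\sigma)\le W(a_{j+1},X_\sigma)\le CW(a_j,X_{a_j})
\le C^2W(a_j,X_\sigma)\le C^2W(\sigma,X_\sigma),
\]
by two applications of the lemma and the monotonicity of $W$ in time. Hence
\[
\PP(\sigma_{j,k}<a_j)\le
2\PP\bigl(B_j\cap\{2^{k-1}/C\le W(a_j,X_{a_j})\le2^kC\}\bigr).
\]
For fixed $j$, the events on the right have bounded overlap in $k$. Thus
$\sum_{k\ge k_0}\PP(H_k)\lesssim\sum_j\PP(B_j)$, which is finite by
Theorem~\ref{thm-Wiener} and \eqref{eq-sum-int}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-stable}]
Put $\alpha=n-2s>0$. We have $\CL\simeq C_{s,2}$ and
$p_t(x)=t^{-n/2s}p_1(t^{-1/2s}x)$. So $\Phi$ is lower semicontinuous and
homogeneous of degree $-\alpha$, with $\Phi(x)\gtrsim|x|^{-\alpha}$. Also,
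$G\le\Phi\le eG+\int_1^\infty p_t(0)\,dt$, so $G$ may be replaced by $\Phi$ in
\eqref{eq-level} for large $\la$. By Theorem~\ref{thm-level}, Lemma~\ref{lem-reg}
and the substitution $\la=cr^{-\alpha}$, condition \eqref{eq-balls} is sufficient
for regularity, and it is also necessary if $\Phi(x)\lesssim|x|^{-\alpha}$.

Assume that $\Phi$ is unbounded on the unit sphere. For $m\ge1$, choose a closed
ball $F_m\subset\{\frac12<|x|<1\}$ on which $\Phi>2^m$, with radius $r_m$ such that
$N_m=2^{-m}r_m^{-\alpha}$ is an integer. Let $m(j)$, $j\ge0$, be the nondecreasing
sequence that takes each value $m$ exactly $N_m$ times, and put
\[
\Om=B(0,1)\setminus\biggl(\{0\}\cup\bigcup_{j=0}^\infty2^{-j}F_{m(j)}\biggr).
\]
The $j$th ball has capacity $c_j\simeq2^{-j\alpha}r_{m(j)}^\alpha$. By
subadditivity, the integral in \eqref{eq-balls} at $x_0=0$ is at most a constant
times $\sum_j2^{j\alpha}c_j\simeq\sum_m2^{-m}<\infty$. On the $j$th ball,
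$\Phi>\la_j:=2^{m(j)+j\alpha}$, and
\[
\sum_{j\ge1}(\la_j-\la_{j-1})c_j\gtrsim\sum_{j\ge1}2^{m(j)}r_{m(j)}^\alpha=\infty.
\]
So the integral in \eqref{eq-level} diverges for $E=\Om^c$, and $0$ is regular.

For $\LL=\sum_i(-\partial_i^2)^s$, the kernel $p_t$ is a product of
one-dimensional stable densities. Hence $p_t(e_1)\simeq t^{1-(n-1)/2s}$ for $t<1$,
and $\Phi(e_1)=\infty$ when $n\ge1+4s$.
\end{proof}

\section{The Kellogg property above the critical order}\label{sect-Kellogg}

\emph{We return to general $\LL$, and write $A=\re\psi$ and
$S(\la)=\{|\psi|\le\la\}$.}

\medskip

Formula \eqref{eq-psi} gives
\[
\psi(\xi+\zeta)-\psi(\xi)-\psi(\zeta)
=2a\xi\cdot\zeta-\int(1-e^{i\xi\cdot y})(1-e^{i\zeta\cdot y})\,d\nu(y).
\]
By the Cauchy--Schwarz inequality, this has modulus at most
$2\sqrt{A(\xi)A(\zeta)}$. Hence the even functions $\sqrt A$ and $\sqrt{|\psi|}$
are subadditive, and by induction,
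\begin{equation}\label{eq-linear}
|\psi(k\zeta)-k\psi(\zeta)|\le k^2A(\zeta),\quad k=0,1,2,\dots.
\end{equation}

The following lemma is essentially due to Kanda~\cite{Kan78} and Rao~\cite{Rao}.
We include a proof.

\begin{lem}\label{lem-energy}
Assume that $\LL$ satisfies \textup{(AC)} but not the Kellogg property. Then there
are a measure $\sigma$ on $\Rn$ and constants $0<c_0\le c_1<\infty$ such that
\[
c_0\le I(\la):=\int\frac{\la+A}{|\la+\psi|^2}\,d\sigma\le c_1
\quad\text{for all }\la\ge1.
\]
\end{lem}

\begin{proof}
For some $E$ and $\theta<1$, the Borel set $\{x\in E:R_E(x)\le\theta\}$ has positive
capacity. Take a compact subset $K$ of it with $c_1:=\CL(K)>0$. Then
$R_K\le\theta$ on $K$, and $K$ is thin at every point.

We first bound $\CL^\la(K)$. By the strong Markov property, the successive hitting
times $\tau_1<\tau_2<\dots$ of $K$ by $x+X$ satisfy
$\EE e^{-\tau_k}\le\theta^{k-1}R_K(x)$. So they tend to infinity, and the number
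$N^x(t)$ of visits to $K$ during $(0,t]$ satisfies
$\EE N^x(t)\le e^tR_K(x)/(1-\theta)$. The function $t\mapsto\int\EE N^x(t)\,dx$ is
therefore finite. It is increasing, and it is additive by translation invariance.
Hence it equals $\kappa t$ for some $\kappa<\infty$, and
\[
\CL^\la(K)=\la^2\int_0^\infty e^{-\la t}\int_{\Rn}\PP(\tau^x_K\le t)\,dx\,dt
\le\kappa.
\]

Let $d\sigma=(2\pi)^{-n}|\hat\mu_K|^2\,d\xi$ and $f=\mu_K*\varphi_\delta$.
By Plancherel's theorem,
\[
\int fU^\la f\,dx=\int\frac{\la+A}{|\la+\psi|^2}|\hat\varphi_\delta|^2\,d\sigma
\le I(\la).
\]
For $\la\ge1$ the left-hand side is at most $c_1$, since $U^\la f\le U^1f\le1$.
Letting $\delta\to0$, we get $I(\la)\le c_1$ by Fatou's lemma.

For the lower bound, let $\omega$ be an independent exponential time of rate $\la$,
and put $Z_x=\int_0^\omega f(x+X_t)\,dt$. Let $K_\delta$ be the closed
$\delta$-neighbourhood of $K$. Then
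\[
\int\EE Z_x\,dx=\frac{c_1}{\la},\quad
\int\EE Z_x^2\,dx=\frac2\la\int fU^\la f\,dx,\quad
\int\PP(Z_x>0)\,dx\le\frac{\CL^\la(K_\delta)}{\la}.
\]
The Cauchy--Schwarz inequality gives $c_1^2\le2I(\la)\CL^\la(K_\delta)$.
Letting $\delta\to0$, we conclude that $I(\la)\ge c_1^2/(2\kappa)$.
\end{proof}

It follows that at \emph{every} large scale the symbol takes an almost purely
imaginary value.

\begin{lem}\label{lem-frequency}
Under the assumptions of Lemma~\ref{lem-energy}, there is a constant $M$ such that
for every $\eps>0$ and all $\la\ge\la_0(\eps)$ there is $\zeta\in\Rn$ with
\[
6\la\le|\psi(\zeta)|\le M\la\quad\text{and}\quad A(\zeta)\le\eps\la.
\]
\end{lem}

\begin{proof}
Note that $\max\{\la,|\psi|\}\le|\la+\psi|\le\la+|\psi|$. Thus
$\sigma(S(\la))\le4\la I(\la)\le4c_1\la$ for $\la\ge1$. For
$\la\ge L:=80c_1/c_0$, this gives
\[
\int_{S(\la/L)}\frac{\la\,d\sigma}{|\la+\psi|^2}\le\frac{4c_1}{L}
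\quad\text{and}\quad
\int_{S(L\la)^c}\frac{\la\,d\sigma}{|\la+\psi|^2}
\le\sum_{i=0}^\infty\frac{\la\,\sigma(S(2^{i+1}L\la))}{(2^iL\la)^2}
\le\frac{16c_1}{L}.
\]
Together, these two integrals are at most $c_0/4$. Moreover,
$J(\la):=\int A|\la+\psi|^{-2}\,d\sigma$ tends to $0$ as $\la\to\infty$, by
dominated convergence. With $\Sigma=S(L\la)\setminus S(\la/L)$, we therefore have
\[
\int_\Sigma\frac{\la\,d\sigma}{|\la+\psi|^2}\ge I(\la)-J(\la)-\frac{c_0}{4}
\ge\frac{c_0}{2}
\]
for large $\la$. So some $\zeta\in\Sigma$ satisfies
$A(\zeta)/\la\le2J(\la)/c_0$. Now replace $\la$ by $6L\la$ and take $M=6L^2$.
\end{proof}

Dilating $S(\la)$ by an integer $m$ shows that $V(m^2\la)\ge m^nV(\la)$ for every
L\'evy operator. Lemma~\ref{lem-frequency} lets us gain one more factor $m$.

\begin{proof}[Proof of Theorem~\ref{thm-Kellogg}\ref{K-a}]
For an integer $k>d$, the function $(1+\psi)^{-k}$ is integrable. Up to a constant,
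it is the Fourier transform of the measure $\int_0^\infty t^{k-1}e^{-t}p_t\,dt$,
which has the same null sets as $G$. So (AC) holds.

Suppose that the Kellogg property fails. Fix an integer $m\ge2$. For large $\la$,
take $\zeta$ from Lemma~\ref{lem-frequency} with $\eps=m^{-4}$.
By \eqref{eq-linear},
\begin{equation}\label{eq-multiples}
5\la\le|\psi(k\zeta)|\le(M+1)m^2\la\quad\text{for }1\le k\le m^2.
\end{equation}
By subadditivity, $S(\la)-S(\la)\subset S(4\la)$. The first inequality in
\eqref{eq-multiples} thus shows that the sets $S(\la)+k\zeta$, $0\le k<m$, are
pairwise disjoint. Consequently, the set
\[
\{m\xi+mk\zeta:\xi\in S(\la),\ 0\le k<m\}
\]
has measure $m^{n+1}V(\la)$. On this set, subadditivity and the second inequality
in \eqref{eq-multiples} give $|\psi|\le M'm^2\la$, where $M'=(1+\sqrt{M+1})^2$.
Hence
\[
V(M'm^2\la)\ge m^{n+1}V(\la)\quad\text{for all large }\la.
\]
Here $V(\la)>0$, since $\psi$ is continuous and $\psi(0)=0$. Iterating and using
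$V(\la)=O(\la^d)$, we find that $m^{n+1}\le(M'm^2)^d$. As $M'$ does not depend on
$m$, letting $m\to\infty$ gives $n+1\le2d$, a contradiction.

Finally, if $|\psi(\xi)|\ge c|\xi|^{2s}$ for large $|\xi|$, then we can take
$d=n/(2s)$. This is less than $\frac12(n+1)$ exactly when $s>n/(n+1)$.
\end{proof}

\section{Thin sets of positive capacity}\label{sect-examples}

\emph{In this section, $\eta_j=2^{-j}$. We write $x^{(j)}$ for the coordinate
$x_i$ of $x\in\Rn$ with $i\equiv j\pmod n$, and $e^{(j)}$ for the corresponding
unit vector.}

\medskip

A jump process without drift can still resemble a uniform rotation when it is
observed modulo a suitable length. We use a sequence of faster and faster
rotations, each with a narrow window. While one rotation passes through its window,
the next makes almost exactly one turn. The process then meets all the windows
simultaneously, but only at isolated times.

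\begin{lem}\label{lem-clock}
Let $T_j$ and $b_j$, $j\ge1$, be integer powers of $2$, and let $\ell_j=b_jT_j$.
Assume that for all large $j$,
\begin{equation}\label{eq-scales}
T_{j+1}\le\eta_jT_j\quad\text{and}\quad\ell_{j+n}\le\eta_jb_jT_{j+1}.
\end{equation}
Assume also that almost surely, for all large $j$,
\begin{equation}\label{eq-clock}
\dist(X^{(j)}_t-b_jt,\ell_j\Z)\le\eta_jb_jt
\quad\text{whenever }\tfrac12T_{j+1}\le t\le T_j.
\end{equation}
Then there is a compact set $K$ with $\CL(K)>0$ which is thin at every point.
\end{lem}

\begin{proof}
By \eqref{eq-scales}, $\ell_j\to0$. Fix $j_0\ge3$ so large that \eqref{eq-scales}
holds and $\ell_j\le1$ for $j\ge j_0$, and that the event $\mathcal G$ that
\eqref{eq-clock} holds for all $j\ge j_0$ has probability at least $\frac12$. Put
\[
t_j=(1-2\eta_j)T_j,\qquad w_j=(1-2\eta_j)b_jT_{j+1},\qquad t_*=t_{j_0},
\]
and
\[
K_m=\{x\in[0,1]^n:x^{(j)}\in\ell_j\Z+[0,w_j]\text{ for }j_0\le j\le m\},
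\qquad K=\bigcap_{m\ge j_0}K_m.
\]
By \eqref{eq-scales}, $w_j<\eta_j\ell_j$, and both $w_j$ and $\ell_j$ are integer
multiples of $\ell_{j+n}$. The $j$th condition in the definition of $K_m$ therefore
retains exactly the proportion $w_j/\ell_j$ of the measure, and
\begin{equation}\label{eq-volume}
|K_m|=\prod_{j=j_0}^m(1-2\eta_j)\frac{T_{j+1}}{T_j}\ge\frac{T_{m+1}}{2T_{j_0}}.
\end{equation}

Suppose that $\mathcal G$ occurs and that $t_{j+1}\le t\le t_j$ with $j\ge j_0$.
By \eqref{eq-clock}, $X_t^{(j)}$ is congruent modulo $\ell_j$ to a number between
\[
(1-\eta_j)b_jt_{j+1}=(1-\eta_j)^2b_jT_{j+1}>w_j
\]
and
\[
(1+\eta_j)b_jt_j<(1-\eta_j)\ell_j<\ell_j-w_j.
\]
Thus $\dist(X^{(j)}_t,\ell_j\Z)>w_j$. It follows that on $\mathcal G$,
\begin{equation}\label{eq-noreturn}
X_t\notin K_m-K_m\quad\text{for }t_{m+1}\le t\le t_*\text{ and }m\ge j_0.
\end{equation}
In particular, $\PP(\tau^x_K\ge t_*)\ge\frac12$ for all $x\in K$. By
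Proposition~\ref{prop-facts}\ref{f-01}, and since $K$ is closed, $K$ is thin at
every point.

It remains to estimate the capacity. Fix $x$ and $m$, and let
\[
O_r=\int_r^{t_*}\chi_{K_m}(x+X_u)\,du,\quad0\le r\le t_*.
\]
Then
\[
\min\{O_0,t_{m+1}\}=\int_0^{t_*}\chi_{K_m}(x+X_r)\chi_{\{O_r\le t_{m+1}\}}\,dr.
\]
If $x+X_r\in K_m$, then \eqref{eq-noreturn}, applied to the increments after time
$r$, shows that $\PP(O_r\le t_{m+1}\mid\FF_r)\ge\frac12$. Hence
\[
\tfrac12\EE O_0\le\EE\min\{O_0,t_{m+1}\}\le T_{m+1}\PP(O_0>0)
\le T_{m+1}e^{t_*}R_{K_m}(x).
\]
Integration in $x$ gives $\frac12t_*|K_m|\le T_{m+1}e^{t_*}\CL(K_m)$.
By \eqref{eq-volume}, $\CL(K_m)\ge t_*e^{-t_*}/(4T_{j_0})$ for all $m$.
So $\CL(K)>0$, by Proposition~\ref{prop-facts}\ref{f-Choquet}.
\end{proof}

To verify \eqref{eq-clock}, we use that a real square-integrable L\'evy process $S$
with mean zero satisfies
\begin{equation}\label{eq-maximal}
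\PP\Bigl(\sup_{t\ge r}\frac{|S_t|}{t}>\eps\Bigr)
\le\sum_{i=0}^\infty\PP\Bigl(\sup_{t\le2^{i+1}r}|S_t|>2^ir\eps\Bigr)
\le\frac{4\Var S_1}{\eps^2r},
\end{equation}
by Doob's inequality. We also need two classical facts about $t\to0$, see
Sato~\cite[Sections~43 and~47]{Sato}. A L\'evy process $Y$ with bounded variation
and zero drift satisfies $Y_t=o(t)$ a.s. An isotropic $2s$-stable process $Y$
satisfies $Y_t=o(t^{1/\beta})$ a.s.\ for every $\beta>2s$.

\begin{proof}[Proof of Theorem~\ref{thm-sub}]
Let $Y$ be the driftless process of bounded variation with L\'evy measure $\nu_0$,
and let $b_j=2^{-2j^2}$. Choose powers of two $T_j\le1$ so small that
$T_{j+1}\le\eta_jT_j$ and
\begin{equation}\label{eq-Y}
\PP\Bigl(\sup_{0<t\le T_j}\frac{|Y_t|}{t}>\tfrac13\eta_jb_j\Bigr)\le\eta_j.
\end{equation}
Since $b_{j+1}=\frac14\eta_j^4b_j$, \eqref{eq-scales} holds with $n=1$. Let either
$m_j=0$ for all $j$, or $m_j=j$ for all $j$, and put
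\[
y_j=\ell_{j+1},\qquad c_j^+=\frac{(m_j+1)b_j}{\ell_{j+1}},\qquad
c_j^-=\frac{m_jb_j}{\ell_{j+1}}.
\]
Then $\int|y|\,d\nu_1=\sum_j(2m_j+1)b_j<\infty$. The process generated by $-\LL$ is
$X=Y+\sum_jZ^j$, where the terms are independent and $Z^j$ is compound Poisson with
L\'evy measure $c_j^+\delta_{y_j}+c_j^-\delta_{-y_j}$. Note that $\EE Z^j_t=b_jt$.

For $i<j$, the process $Z^i$ takes values in $\ell_j\Z$. Hence, modulo $\ell_j$,
\[
X_t-b_jt\equiv Y_t+S^j_t+t\sum_{i>j}b_i,
\quad\text{where }S^j_t=\sum_{i\ge j}(Z^i_t-b_it).
\]
Here $\sum_{i>j}b_i\le\frac13\eta_jb_j$ and
\[
\Var S^j_1=\sum_{i\ge j}(2m_i+1)b_i\ell_{i+1}\lesssim jb_j\ell_{j+1}
\le j\eta_j^4b_j^2T_{j+1}.
\]
By \eqref{eq-maximal}, the probability that $|S_t^j|>\frac13\eta_jb_jt$ for some
$t\ge\frac12T_{j+1}$ is at most a constant times $j\eta_j^2$. Together with
\eqref{eq-Y} and the Borel--Cantelli lemma, this proves \eqref{eq-clock}.
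Lemma~\ref{lem-clock} now applies.
\end{proof}

When $s>\frac12$, the speeds $b_j$ must tend to infinity in order to dominate the
stable part. We cancel each rotation by backward jumps of one full turn, which it
does not see. These jumps disturb the slower rotations in the same coordinate, so
we use the $n$ coordinates in turn. This is where the bound $n/(n+1)$ comes from.

\begin{proof}[Proof of Theorem~\ref{thm-Kellogg}\ref{K-b}]
For $n=1$ we have $s<\frac12$, and the claim follows from Theorem~\ref{thm-sub}.
Let $n\ge2$ and choose $\beta$ with $\max\{1,2s\}<\beta<2n/(n+1)$. Then
$1-1/\beta<(n-1)/(2n)$, so there are positive integers $k$ and $l$ with
\begin{equation}\label{eq-kl}
1-\frac1\beta<\frac lk<\frac{n-1}{2n}.
\end{equation}
After multiplying both by $2$, we have $\gamma:=2k(n-1)-4ln\ge4$. Put
\[
T_j=2^{-kj^2},\qquad b_j=2^{lj^2},\qquad\ell_j=b_jT_j,\qquad
v_j=b_j\ell_j=2^{-(k-2l)j^2}.
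\]
Since $k>2l$, the numbers $\ell_j$ decrease and $\sum_{i\ge j}v_i\le2v_j$.
Moreover,
\begin{equation}\label{eq-vj}
\frac{v_{j+n}}{b_j^2T_{j+1}}=2^{-\gamma j+k-(k-2l)n^2}\lesssim\eta_j^4.
\end{equation}
As $b_j\ell_{j+n}\le v_{j+n}$, it follows that \eqref{eq-scales} holds for large $j$.

Let $N^j$ and $\widetilde N^j$, $j\ge1$, be independent Poisson processes with rates
$b_j/\ell_{j+n}$ and $b_j/\ell_j$, respectively. The process
\[
Z^j=\ell_{j+n}N^j-\ell_j\widetilde N^j
\]
has mean zero and $\Var Z^j_1\le2v_j$. So $Z=\sum_jZ^je^{(j)}$ converges in $L^2$
and defines a L\'evy process without Gaussian part. Let $-\MM$ be its generator.
The process associated with $(-\Delta)^s+\MM+b\cdot\nabla$ is $X=Y+Z$, where $Y$ is
an independent isotropic $2s$-stable process with drift $-b$.

If $i\le j-n$, then $Z^i$ takes values in $\ell_j\Z$, and so does
$\ell_j\widetilde N^j$. Hence, modulo $\ell_j$,
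\[
X_t^{(j)}-b_jt\equiv Y^{(j)}_t+S^j_t,\quad\text{where }
S^j_t=(\ell_{j+n}N^j_t-b_jt)+\sum_{i=1}^\infty Z_t^{j+in}.
\]
Here $\Var S^j_1\le5v_{j+n}$. By \eqref{eq-maximal} and \eqref{eq-vj}, the
probability that $|S^j_t|>\frac12\eta_jb_jt$ for some $t\ge\frac12T_{j+1}$ is at
most a constant times $\eta_j^2$. Almost surely, this happens for only finitely
many $j$.

Finally, $Y_t=o(t^{1/\beta})$ a.s., since $\beta>\max\{1,2s\}$. So almost surely,
for all large $j$ and $\frac12T_{j+1}\le t\le T_j$,
\[
\frac{|Y_t|}{t}\le t^{1/\beta-1}\le2\cdot2^{k(1-1/\beta)(j+1)^2}
\le\tfrac12\eta_jb_j,
\]
by the first inequality in \eqref{eq-kl}. Thus \eqref{eq-clock} holds, and
Lemma~\ref{lem-clock} completes the proof.
\end{proof}

The operators in Theorem~\ref{thm-Kellogg}\ref{K-b} have smooth heat kernels, since
$\re\psi\ge|\xi|^{2s}$, and the set $K$ has measure zero. If $B$ is an open ball
containing $K$, then Lemma~\ref{lem-reg} shows that every point of $K$ is an
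irregular boundary point of $B\setminus K$, although $\CL(K)>0$.

Our arguments do not decide the borderline case.

\begin{openprob}
Let $n\ge2$ and $s=n/(n+1)$. Does $(-\Delta)^s+\MM$ have the Kellogg property for
every L\'evy operator $\MM$?
\end{openprob}

\end{document}
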